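\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\renewcommand{\bold}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ed}[1]{\mathsf{#1}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\IV}{\mathrm{IV}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Mixing flows with non-degenerate saddles]{Mixing flows with non-degenerate saddles and simple spectrum on orientable and non-orientable surfaces}
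\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed connected surface, orientable or not, carries a smooth, area preserving, mixing flow with non-degenerate fixed points and no saddle connections exactly when its Euler characteristic is at most $-2$. The flow can be chosen real-analytic, with simple and purely singular spectrum. We also obtain mixing with any prescribed eigenvalues at the saddles, except when there are just two saddles and their eigenvalues agree.
\end{abstract}

\maketitle

\section{Introduction}

\bold{Motivation and main result.}
Katok, Sinai and Stepin asked in 1975 whether a smooth area preserving flow on a surface can be mixing when all of its fixed points are non-degenerate saddles \cite{KSS}. Chaika and Wright constructed such a flow, with no saddle connections, on the orientable surface of genus 5, and asked whether genus 2 is possible \cite[Theorem 1.1, Problem 1.3]{CW}. We determine all closed surfaces on which these flows exist.

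\begin{thm}\label{T:main}
A closed connected surface $M$, orientable or not, carries a mixing, smooth, area preserving flow with only non-degenerate fixed points and no saddle connections if and only if $\chi(M)\leq -2$. On each such surface the flow can be chosen real-analytic, with simple and purely singular spectrum.
\end{thm}

Area means a smooth positive density. A saddle connection is an orbit that tends to a saddle in both directions of time; the two saddles may coincide. Simple spectrum means that the translates of a single function span a dense subspace of $L^2$.

The surfaces in question are the orientable ones of genus at least 2 and the connected sums of at least four projective planes. The existence part of Theorem \ref{T:main} follows from a more precise statement.

\begin{thm}\label{T:eigen}
Let $N=-\chi(M)\geq 2$, and let $\lambda_1,\ldots,\lambda_N$ be positive numbers, with $\lambda_1\neq\lambda_2$ if $N=2$. There is a mixing, real-analytic, area preserving flow on $M$ with no saddle connections, whose fixed points are $N$ saddles with eigenvalues $\pm\lambda_1,\ldots,\pm\lambda_N$.

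If $N$ is even, or if $\lambda_1^{-1}=\lambda_2^{-1}+\lambda_3^{-1}$, the flow can also be chosen to have simple and purely singular spectrum.
\end{thm}

\bold{Shearing in a cylinder.}
As in Kochergin's work \cite{Ko}, mixing comes from the shearing of transverse segments along the flow. Our flow is a limit of flows whose orbits are closed, apart from saddle connections. Each approximation has one cylinder of closed orbits of almost full area.

Two numbers describe the period as a function of position in this cylinder. The \emph{asymmetry} is the difference between the logarithmic singularities at the two ends. The \emph{charge} is the average slope that remains when these singularities are removed. Large charge means strong shearing.

\bold{Moves.}
We pass from one approximation to the next by a perturbation of size $\e$ that makes orbits drift across the cylinder. The shear along a drifting orbit is a telescoping sum. It can therefore be estimated at all times, with no Diophantine condition. A non-zero asymmetry produces a charge of order $\log(1/\e)$, and later moves keep a definite part of it. Four explicit moves, together with a simple twist, suffice for all surfaces.

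On an orientable surface the total charge vanishes, so a small second cylinder has to hold the opposite charge. We absorb that cylinder gradually. On a non-orientable surface no second cylinder is needed.

\bold{The spectrum.}
When the asymmetry vanishes we can twist as often as we like while hardly changing the charge. Twisting forever would give a special flow over a Liouville rotation, and we show that it has simple singular spectrum. Long finite pauses of this kind pass both properties to the limit.

\bold{Open problems.}
We make no claim when $N=2$ and $\lambda_1=\lambda_2$. The diagrams we use are then all symmetric.

\begin{prob}
Does the connected sum of four projective planes carry a mixing area preserving flow with no saddle connections, whose fixed points are two non-degenerate saddles with equal eigenvalues?
\end{prob}

\begin{prob}
For odd $N$, can simple singular spectrum be obtained with no relation among the eigenvalues?
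\end{prob}

\bold{Some pointers to the literature.}
Mixing is known with degenerate saddles \cite{Ko}, and on minimal components with asymmetric saddle loops \cite{SK}; see also \cite{FKZ}. On orientable surfaces, typical minimal flows with non-degenerate saddles are not mixing \cite{Sch,Ul} and have singular spectrum \cite{CFKU,FKU}. On non-orientable surfaces even minimality is exceptional \cite{No}, although it occurs with four or more crosscaps \cite{Gu,EPS}.

Fayad constructed smooth mixing flows with singular spectrum on $\mathbb T^3$ \cite{Fa06}, and $C^1$ mixing flows of rank one \cite{Fa05}. A smooth diffeomorphism of $\mathbb T^3$ with simple Lebesgue spectrum is announced in \cite{OAI}.

Several of our ideas are borrowed. Approximation by non-minimal systems, with slow exchange of mass between components, goes back to \cite{Ve,Ka73,Sa}. Its use to create asymmetry is the central idea of \cite{CW}. Our diagrams are the separatrix diagrams of \cite{KZ}, with flips allowed. The integration by parts in Section \ref{S:mix} follows \cite{FU}. Section \ref{S:spec} combines weak limits as in \cite{FL,CFKU}, Fayad's use of small, nearly periodic sets \cite{Fa06}, and the multiplicity bound of Katok and Stepin \cite{KS}.

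\bold{The organization of this paper.}
Section \ref{S:mix} gives a criterion for mixing. Sections \ref{S:per} and \ref{S:moves} describe the approximations and the moves, and Section \ref{S:shear} estimates the shear during a move. Section \ref{S:spec} treats special flows over Liouville rotations. We prove Theorem \ref{T:eigen} in Section \ref{S:limit} and rule out $\chi(M)\geq-1$ in Section \ref{S:small}.

\section{Shearing and mixing}\label{S:mix}

Let $\mu$ be an area density of total mass 1 on $M$. Let $\varphi_t$ be the flow of a smooth vector field $X$ that preserves $\mu$ and whose zeros form a non-empty set $\Sigma$ of non-degenerate saddles. Then $\omega=\iota_X\mu$ is a closed \emph{twisted} 1-form: it is defined once a local orientation is chosen, and changes sign with that choice. Since $\omega$ determines $X$, we also speak of the flow $\omega$. Transverse lengths are measured with $\omega$.

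Fix a Riemannian metric, and on $M\setminus\Sigma$ set
$$r=|\omega|,\qquad Y=\omega^\sharp/r^2,\qquad \psi=\dv_\mu Y.$$
As $\omega$ is closed, $\omega(X)=0$ and $\omega(Y)=1$, the bracket $[X,Y]$ is a multiple of $X$. Differentiating $\mu(X,Y)=1$ along $Y$ gives $[X,Y]=\psi X$. Carry a local orientation along the orbit, and define the \emph{shear}
$$\sigma_t=\int_0^t\psi\circ\varphi_s\,ds,\qquad\text{so that}\qquad D\varphi_t\,Y=Y-\sigma_tX.$$
Thus $\sigma_t(x)$ is the derivative, with respect to transverse length, of the travel time between the $Y$-curves through $x$ and $\varphi_tx$. Neither $|\sigma_t|$ nor $Y/\sigma_t$ depends on the choice of orientation.

\begin{prop}\label{P:mix}
If the flow is ergodic and $|\sigma_t|/t\to\infty$ in measure as $t\to\infty$, then the flow is mixing.
\end{prop}

\begin{proof}
Since $r$ is comparable to the distance to $\Sigma$,
$$|Xr|\leq Cr,\qquad |Yr|\leq C/r,\qquad|\psi|\leq Cr^{-2},\qquad|Y\psi|\leq Cr^{-4}.$$
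For $t\geq1$ let $\rho_t=t^{-2}\int_0^tr^{-4}\circ\varphi_s\,ds$. These functions are bounded in measure. Indeed, an orbit that enters $\{r^2<\delta/t\}$ before time $t$ lies in $\{r^2<C\delta/t\}$ at an integer time, so such points have measure $O(\delta)$. The integral of $\rho_t$ over the other points is at most $t^{-1}\int_{r^2\geq\delta/t}r^{-4}d\mu=O(1/\delta)$.

For a smooth function $a$ on $M\setminus\Sigma$, integration by parts in $s$ gives
$$Y\int_0^ta\circ\varphi_s\,ds=\int_0^t(Ya+\psi a)\circ\varphi_s\,ds-\sigma_t\,a\circ\varphi_t.$$
Also $\max_{0\leq s\leq t}r^{-4}\circ\varphi_s\leq Ct^2\rho_t$. Taking $a=\psi$ and $a=r^{-4}$, we obtain
\begin{equation}\label{E:Y}
|Y\sigma_t|\leq Ct^2\rho_t+C|\sigma_t|\,r^{-2}\circ\varphi_t,\qquad
|Y\rho_t|\leq Ct\rho_t^{3/2}+t^{-2}|\sigma_t|\,r^{-4}\circ\varphi_t .
\end{equation}

Let $f,g\in C_c^\infty(M\setminus\Sigma)$. The average $A_Tf=\frac1T\int_0^Tf\circ\varphi_s\,ds$ tends to $\int f$ in $L^2$. Moreover $f-A_Tf=XF$, where $F=-\int_0^T(1-s/T)f\circ\varphi_s\,ds$ is in $C_c^\infty(M\setminus\Sigma)$. So it suffices to prove $\int g\,(XF)\circ\varphi_t\,d\mu\to0$ for each such $F$.

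Let $\beta$ be an even smooth cutoff, equal to 1 on $[-1,1]$ and supported in $[-2,2]$. For large $B,K$ put $\zeta=\beta(\rho_t/B)\big(1-\beta(\sigma_t/(Kt))\big)$. Since $Y(F\circ\varphi_t)=(YF)\circ\varphi_t-\sigma_t(XF)\circ\varphi_t$,
$$\int g\zeta\,(XF)\circ\varphi_t\,d\mu=\int\frac{g\zeta}{\sigma_t}(YF)\circ\varphi_t\,d\mu+\int F\circ\varphi_t\,\dv_\mu\Big(\frac{g\zeta Y}{\sigma_t}\Big)d\mu .$$
On the supports of these integrands, $r$ and $r\circ\varphi_t$ are bounded below, $\rho_t\leq2B$, and $|\sigma_t|\geq Kt$. By \eqref{E:Y} the right side is $O(B/K^2+\sqrt B/K)+o(1)$, with a constant depending on $F$ and $g$. Replacing $\zeta$ by 1 costs $O(\mu\{\rho_t>B\})+o(1)$. Let $t$, then $K$, then $B$ tend to infinity.
\end{proof}

\section{Periodic flows}\label{S:per}

\bold{Diagrams.}
Call a flow \emph{periodic} if every separatrix is a saddle connection, called an \emph{edge}, and the complement of the edges and saddles is a union of cylinders of closed orbits. Choose a left and a right side for each cylinder. Reading its two boundaries in the direction of the flow gives two cyclic words, which we write as $(\text{left}\mid\text{right})$. The list of these words is the \emph{diagram}.

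Each edge occurs twice. Two consecutive letters, such as $\ed{za}$, name the \emph{sector} between an incoming and an outgoing separatrix of a saddle. Each of the four sectors at a saddle occurs once.

Conversely, any connected system of words with these properties comes from a smooth periodic flow with any prescribed eigenvalues $\pm\lambda_P$. Take the field $\lambda_P(x\partial_x-y\partial_y)$, with area $dx\,dy$, near each saddle $P$. Join these pieces by flow boxes along the edges, and join the resulting boundary circles in pairs by annuli of closed orbits. The Euler characteristic is minus the number of saddles. The surface is orientable exactly when the sides can be chosen so that every edge occurs once on the left and once on the right.

We call $c_P=1/\lambda_P$ the \emph{weight} of each sector at $P$.

\begin{lem}\label{L:family}
Given a diagram and eigenvalues, there are a real-analytic density $\mu$ of mass 1, a number $h_0>0$, and a closed ball $\cB$ in a finite dimensional affine space of real-analytic closed twisted forms, with the following properties.
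\begin{enumerate}
\item The center of $\cB$ has the given diagram. All flows in $\cB$ have the same saddle set $\Sigma$ and the given eigenvalues.
\item The twisted periods relative to $\Sigma$ are affine coordinates on $\cB$.
\item Each saddle $P$ has a square neighborhood, varying smoothly with $\omega\in\cB$. An orbit that passes through a given sector at transverse distance $h\leq h_0$ from $P$ crosses the square in time $c_P\log(1/h)+E(h)$. Here $E\in C^2[0,h_0]$ depends continuously on $\omega$, and $E(0)$ is a sum of two terms, one for each separatrix bounding the sector.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the smooth model above. Choose closed twisted forms that vanish near $\Sigma$ and give a basis of the twisted relative cohomology of $(M,\Sigma)$. Give $M$ an analytic structure and an analytic metric \cite{Gr}. Each of these forms, and the model form, is a harmonic form plus the differential of a twisted function. Harmonic forms are analytic. Replace each such function, and the density, by a nearby analytic one with the same jet of order 20 on $\Sigma$. Relative periods are unchanged, so the edges and cylinders of the model persist. Scale the density and the forms by a common constant to normalize the mass. This gives (1) and (2) for a small ball.

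By the Morse lemma with parameters, there are coordinates near $P$ in which $\omega=\lambda_Pd(xy)$ and $\mu=(1+b)\,dx\,dy$, where $b$ vanishes to order 10 at the origin. The crossing time is $c_P\int(1+b)\,dx/x$ along the hyperbola $\lambda_P|xy|=h$. Split the integral of $b$ at the point where $|x|=|y|$, and parametrize each half by its larger coordinate. Each half can be differentiated three times in $h$ with bounded result. At $h=0$ it becomes an integral along one separatrix. This gives (3).
\end{proof}

In the rest of this section and in Sections \ref{S:moves}, \ref{S:shear} and \ref{S:limit}, all flows lie in $\cB$, and $C$ denotes a constant depending only on $\cB$.

\bold{Asymmetry and charge.}
Let $Z$ be a cylinder of width $w$. Let $F(v)$ be the period of the orbit at distance $v$ from the left boundary, so that the shear of one circuit is $F'(v)$. Let $c^-$ and $c^+$ be the total weights of the left and right sectors. By Lemma \ref{L:family},
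\begin{equation}\label{E:H}
F(wu)=c^-\log\frac1u+c^+\log\frac1{1-u}+H(u),\qquad H\in C^2[0,1].
\end{equation}
The \emph{asymmetry} and the \emph{charge} of $Z$ are
$$\Delta(Z)=c^+-c^-,\qquad Q(Z)=H(1)-H(0).$$

For an edge $\ed e$, let $\ell(\ed e)$ be the time it spends between the squares at its ends, plus the two terms of Lemma \ref{L:family}(3) that belong to it. This number is continuous in $\omega$ as long as the edge persists. Let $\ell^-$ and $\ell^+$ be the sums of $\ell$ over the letters of the left and right words. Then $F(h)=c^-\log(1/h)+\ell^-+o(1)$ as $h\to0$, and similarly on the right. Hence
\begin{equation}\label{E:ell}
Q(Z)=\ell^+-\ell^-+\Delta(Z)\log(1/w).
\end{equation}
Suppose an oriented diagram has two cylinders $U,V$. Each edge occurs once on each side, and each saddle has two left and two right sectors. Therefore
\begin{equation}\label{E:UV}
\Delta(V)=-\Delta(U),\qquad\text{and}\qquad Q(V)=-Q(U)\ \text{ if }\Delta(U)=0.
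\end{equation}

For $\kappa\geq1$, call $Z$ \emph{$\kappa$-tame} if $w\leq\min(h_0/2,1/\kappa)$ and every cylinder of the flow has width at least $w/\kappa$. The \emph{$\delta$-interior} of $Z$ is the part where $\delta\leq u\leq1-\delta$.

\begin{lem}\label{L:tame}
If $Z$ is $\kappa$-tame, then $|H'-Q(Z)|\leq C\kappa^2$ and $w|H|\leq C$. In particular the $\delta$-interior of $Z$ omits area at most $C\sqrt\delta$ from $Z$.
\end{lem}

\begin{proof}
Cut the cylinder into its passages through the squares close to the separatrices, and pieces of duration about 1 that stay in a fixed compact subset of $M\setminus\Sigma$. Each piece has area at least $w/C$, so there are $O(1/w)$ pieces. Hence $F$ is a sum of terms $c_P\log(1/h)$, one for each passage, and a remainder whose first two derivatives are $O(1/w)$.

The passages through boundary sectors give the logarithms in \eqref{E:H}. Every other passage is separated from its saddle by a whole cylinder, and different passages through one sector are disjoint. So the $j$-th nearest of them has $h\geq w/\kappa+(j-1)w$. Summing $w^2/h^2$ and $w/h$ gives
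$$|H''|\leq C\kappa^2,\qquad |H'|\leq C(\kappa+\log(1/w)).$$
The first bound controls $H'-Q(Z)$. The second controls $wH$, because $w\int_0^1F(wu)\,du=\mu(Z)\leq1$. The last assertion follows by integrating \eqref{E:H}.
\end{proof}

\section{Moves}\label{S:moves}

\bold{Four diagrams.}
Let $P_1,P_2$ be saddles, of weights $c_1,c_2$. The edges $\ed z,\ed e$ run from $P_1$ to $P_2$, and $\ed a,\ed b,\ed t$ run from $P_2$ to $P_1$. The edges $\ed p,\ed q$ are loops at $P_1,P_2$ respectively. Consider the following diagrams.
$$\begin{array}{c|c|c|c}
&U&V&\Delta(U)\\ \hline
\I&(\ed{za}\mid\ed{zb})&(\ed{eb}\mid\ed{ea})&0\\
\II&(\ed{zqt}\mid\ed{ztp})&(\ed p\mid\ed q)&c_1-c_2\\
\III&(\ed{ppzt}\mid\ed{zqqt})&\emptyset&2(c_2-c_1)\\
\IV&(\ed{zaea}\mid\ed{zbeb})&\emptyset&0
\end{array}$$
The first two are orientable and the last two are not.

We insert a \emph{handle} in an edge by replacing its two occurrences with
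$$\ed z'\ed g_1\ed g_2\ed g_3\ed z''\qquad\text{and}\qquad\ed z'\ed g_3\ed g_2\ed g_1\ed z''.$$
Here $\ed g_1,\ed g_3$ run from one new saddle to another, and $\ed g_2$ runs back. The two words have equal weight. We insert a \emph{crosscap} by replacing one occurrence with $\ed z'\ed z''$ and the other with $\ed z'\ed{kk}\ed z''$, where $\ed k$ is a loop at one new saddle. An edge with insertions is a \emph{chain}.

The letter $\ed z$ may stand for any chain. We also allow one \emph{extra handle}. It lies in $\ed a$ in diagram I, in $\ed t$ in diagrams II and III, and in $\ed b$ in diagram IV. A diagram is \emph{balanced} if $\Delta(U)=0$.

\bold{Perturbations.}
Let $\omega$ be periodic. Assign an integer \emph{flux} to each occurrence of each edge, subject to two conditions.
\begin{itemize}
\item The two fluxes of an edge are equal if it occurs once on the left and once on the right, and opposite otherwise.
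\item The two words of each cylinder $Z$ have the same total flux $d_Z\geq0$.
\end{itemize}
Cut each cylinder along an arc joining saddles on its two boundaries. This gives a cell decomposition with vertex set $\Sigma$, and the conditions say that the fluxes define a twisted cocycle. So if $\omega$ is interior to $\cB$, for small $\e>0$ there is a form $\omega_\e\in\cB$ with the following periods. Its integral along each occurrence is $-\e$ times the flux. If $d_Z=0$, its integral along the arc of $Z$ is unchanged. If $d_Z>0$, that integral is a multiple of $\e$ within $d_Z\e$ of the old width, in any residue class modulo $d_Z\e$ that we choose. Note that $\omega_\e\to\omega$ as $\e\to0$.

The orbits of $\omega_\e$ are the level curves of its local primitives, and they can be traced as follows. In a cylinder with $d_Z>0$, use a primitive of $\omega_\e/\e$ that increases to the right. Boundary sectors lie at integer \emph{levels}, and the level drops by the flux along each edge. The orbits between consecutive levels form a \emph{strip}, which drifts $d_Z$ units to the right on each circuit.
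\begin{itemize}
\item On the left boundary, a strip enters $Z$ through an edge along which the level drops past it, and leaves through one along which the level rises past it. On the right boundary these roles are reversed.
\item A left sector at level $j$ borders the strip $[j,j+1]$. A right sector at level $j$ borders $[j-1,j]$.
\item Going through an edge that occurs twice on the same side exchanges left and right for the strip.
\end{itemize}

\bold{Twists.}
Suppose an edge occurs on both sides of $U$. Give it flux 1 and all other edges flux 0. The strip entering through this edge borders all left sectors of $U$ in order, crosses $U$, borders all right sectors in order, and closes up. So $\omega_\e$ is periodic, with the same diagram. Its cylinder $U'$ has width $\e$, the chosen edge is replaced by a new one, and $V$ and the other edges persist. We call this move a \emph{twist}.

\bold{The four main moves.}
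Let $m\geq1$ be an integer. In each move $\ed z$ has flux zero.
\begin{itemize}
\item[$\I\to\II$.] Give $\ed a,\ed b$ flux 1 and $\ed e$ flux $m$. Choose the residue class so that the strip entering $V$ through $\ed b$ leaves through $\ed a$.
\item[$\II\to\I$.] Give $\ed p,\ed q$ flux 1 and $\ed t$ flux $m$. Choose the residue class so that the strip entering $U$ through $\ed q$ leaves through $\ed p$.
\item[$\III\to\IV$.] Give $(\ed{ppzt}\mid\ed{zqqt})$ the fluxes $(-1,1,0,1\mid0,1,-1,1)$.
\item[$\IV\to\III$.] Give $(\ed{zaea}\mid\ed{zbeb})$ the fluxes $(0,1,1,-1\mid0,-1,1,1)$.
\end{itemize}
If there is an extra handle, the flux of its chain is carried by the last edge of the chain in the move $\I\to\II$, and by the first edge in the other three moves. The other edges of the chain have flux zero.

\begin{lem}\label{L:moves}
Each move gives a periodic flow with the indicated diagram, except that $\I\to\II$ gives its mirror image. The chain $\ed z$ persists, and the extra handle, if present, arrives in the edge specified above. The new cylinders are as follows.
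{\small
$$\begin{array}{c|c|c|l|l|l}
\text{move}&&\text{width}&\text{route}&\text{left sectors}&\text{right sectors}\\ \hline
\I\to\II&U'&\e&\ed a,U,\ed b,V&\ed{az},\ed{za},\ed{be}&\ed{bz},\ed{zb},\ed{ea}\\
&V'&m\e&\ed e,V&\ed{eb}&\ed{ae}\\ \hline
\II\to\I&U'&m\e&\ed t,U&\ed{tz},\ed{zq}&\ed{pz},\ed{zt}\\
&V'&\e&\ed q,U,\ed p,V&\ed{qt},\ed{pp}&\ed{tp},\ed{qq}\\ \hline
\III\to\IV&U'&\e&\ed p,U,\ed q,\ed t&\ed{pz},\ed{zt},\ed{pp},\ed{qt}&\ed{tz},\ed{zq},\ed{tp},\ed{qq}\\ \hline
\IV\to\III&U'&\e&\ed a,U,\ed b,\ed e&\ed{az},\ed{za},\ed{be},\ed{ae}&\ed{bz},\ed{zb},\ed{eb},\ed{ea}
\end{array}$$}
The route lists the old edges and cylinders crossed in one period.
\end{lem}

\begin{proof}
In the first two moves all fluxes are non-negative. A strip entering through an edge borders the sectors that follow this edge, up to the next edge of positive flux. A strip leaving through an edge borders the sectors that precede it, back to the previous edge of positive flux. This gives the first four rows.

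In III, the left sectors $\ed{tp},\ed{pp},\ed{pz},\ed{zt}$ have levels $0,1,0,0$. The right sectors $\ed{tz},\ed{zq},\ed{qq},\ed{qt}$ have levels $0,0,-1,0$, up to a common constant. Each circuit lowers all levels by 1. The strip entering through the second $\ed p$ borders $\ed{pz},\ed{zt}$ and, one circuit later, $\ed{pp}$. It crosses $U$, borders $\ed{qq},\ed{tz},\ed{zq}$, and leaves through the first $\ed q$. It returns reversed through the second $\ed q$, borders $\ed{qt}$, goes through $\ed t$, and borders $\ed{tp}$. It then leaves through the first $\ed p$, which reverses it again and closes it up.

In IV, the left sectors $\ed{az},\ed{za},\ed{ae},\ed{ea}$ have levels $0,0,-1,-2$, and the right sectors $\ed{bz},\ed{zb},\ed{be},\ed{eb}$ have levels $0,0,1,0$. The strip entering through the first $\ed a$ borders $\ed{ae},\ed{az},\ed{za}$. It crosses $U$, borders $\ed{bz},\ed{zb},\ed{eb}$, and leaves through the second $\ed b$. It returns reversed, borders $\ed{be}$, goes through $\ed e$, borders $\ed{ea}$, and closes up through the second $\ed a$.

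In each move these strips use all the flux. Every orbit eventually leaves the old cylinder it is in, so there are no other cylinders.

Write $[\ed x,\ed y]$ for the new edge that starts along the old edge $\ed x$ and ends along the old edge $\ed y$. The rows of the table spell the asserted diagrams when the new edges are named as follows:
$$\begin{array}{llll}
\I\to\II,\ \IV\to\III:&\ed t=[\ed a,\ed b],&\ed p=[\ed e,\ed a],&\ed q=[\ed b,\ed e];\\
\II\to\I:&\ed a=[\ed q,\ed t],&\ed b=[\ed t,\ed p],&\ed e=[\ed p,\ed q];\\
\III\to\IV:&\ed a=[\ed t,\ed p],&\ed b=[\ed q,\ed t],&\ed e=[\ed p,\ed q].
\end{array}$$

Sectors joined by edges of zero flux have the same level and stay together. This accounts for the chain $\ed z$, whose left word remains on the left. In $\I\to\II$ the two words of the extra handle follow $\ed{za}$ and $\ed{ea}$, so they lie in $[\ed a,\ed b]$. In $\II\to\I$ and $\III\to\IV$ they precede $\ed{tz}$ and $\ed{tp}$, so they lie in $[\ed q,\ed t]$. In $\IV\to\III$ they precede $\ed{bz}$ and $\ed{be}$, so they lie in $[\ed a,\ed b]$.
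\end{proof}

Taking a mirror image only renames the sides, and we do so freely.

\bold{Rounds.}
Let $M$ and $\lambda_1,\ldots,\lambda_N$ be as in Theorem \ref{T:eigen}, and put $c_i=1/\lambda_i$. We choose a starting diagram for $M$.
\begin{enumerate}
\item[(i)] Suppose $N$ is even and the weights are not all equal. Renumber so that $c_1\neq c_2$. Use II if $M$ is orientable and III otherwise, with $(N-2)/2$ handles in $\ed z$. Then II and III are unbalanced, while I and IV are balanced.
\item[(ii)] Suppose $N\geq4$ is even and all weights are equal. Use the same diagrams, but make one of the handles the extra handle. Then II and III are balanced. Diagrams I and IV are unbalanced, because the extra handle adds weight to just one side of $U$.
\item[(iii)] Suppose $N$ is odd, so that $M$ is non-orientable. Use III, and insert in $\ed z$ a crosscap at $P_3$, with its loop on the right. Insert $(N-3)/2$ handles in $\ed z''$. Then $\Delta(U)=2(c_2+c_3-c_1)$ in III, and $\Delta(U)=2c_3\neq0$ in IV.
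\end{enumerate}
The diagram in (iii) has a second reading as III. Take its mirror image, and let $P_3,P_1,\ed z'$ play the roles of $P_1,P_2,\ed t$. The chain from $P_3$ through $P_2$ to $P_1$ plays the role of $\ed z$.

A \emph{round} begins with one twist for each edge that occurs on both sides of $U$. It continues with $\II\to\I\to\II$ or $\III\to\IV\to\III$. In case (iii) we then repeat $\III\to\IV\to\III$ with the second reading.

A round returns to the starting diagram, and gives non-zero flux to every edge of the flow it began with. It contains a move from an unbalanced diagram. Under the last hypothesis of Theorem \ref{T:eigen} it also visits a balanced diagram.

\section{Shearing during a move}\label{S:shear}

Fix a periodic flow $\omega$ with one of our diagrams, and a move with parameter $m$; put $m=1$ if the move has no parameter. Let $U',V'$ be the cylinders of $\omega_\e$. Put $\theta=1/(m+1)$ for the move $\I\to\II$, and $\theta=0$ otherwise. For small $\e$, the cylinder $U'$ is $m$-tame.

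\begin{prop}\label{P:shear}
Given $K,\kappa,m$ and $0<\delta<\frac12$ with $\theta\leq\delta/2$, there is a number $Q_*$, independent of $\omega$, with the following property. If $U$ is $\kappa$-tame and $|Q(U)|\geq Q_*$, then there are $T$ and $\e_0$ such that the shear of $\omega_\e$ satisfies
$$\mu\{|\sigma_t|\leq Kt\}\leq2\mu(V)+\mu(V')+C\sqrt\delta\qquad\text{for all }t\geq T,\ \e<\e_0.$$
\end{prop}

The point is that $T$ does not depend on $\e$.

\begin{prop}\label{P:charge}
As $\e\to0$ the following hold.
\begin{enumerate}
\item $\mu(V')$ tends to $\frac m{m+1}\mu(V)$ for $\I\to\II$, to $\mu(V)+\frac1{m+1}\mu(U)$ for $\II\to\I$, and to $\mu(V)$ for a twist.
\item If $\omega$ is unbalanced, then $|Q(U')|\to\infty$.
\item If $\omega$ is balanced, then $|Q(U')|\geq\frac12|Q(U)|-O(1)$, with a constant depending only on $m$ and $\cB$. For a twist, $Q(U')\to Q(U)$.
\end{enumerate}
\end{prop}

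In this section the constants in $O(\cdot)$ may depend on $m,\kappa,\delta$ and $\cB$, but not on $\omega$. We write $O_\omega$ when they may depend on $\omega$. The symbol $o(\cdot)$ refers to $\e\to0$ with $\omega$ fixed, and is uniform in time and in the initial point.

\bold{Runs.}
Let $Z$ be a cylinder of $\omega$, with width $w$, period function $F$, and $d=d_Z>0$. Fix a transversal across $Z$. Let $v$ be $\omega_\e$-length along it, measured from the level of a left sector. There is a constant $b=O(1)$, which we take to be at least $4d$, with the following property. For $b\e\leq v\leq w-b\e$, the orbit of $\omega_\e$ starting at $v$ goes once around $Z$ and returns at $v+d\e$. It passes each boundary sector at a distance within $b\e/2$ of $v$ or of $w-v$.

By Lemma \ref{L:family}, the return time $F_\e(v)$ is the sum of the corresponding logarithms and a remainder. The remainder converges to that of $F$ uniformly, together with its derivative. Hence
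\begin{equation}\label{E:step}
F_\e'(v)=\frac{F(v+d\e)-F(v)}{d\e}+O\Big(\frac\e{\min(v,w-v)^2}\Big)+o(1).
\end{equation}

A \emph{run} is a sequence of $L$ consecutive circuits of this kind, from $v$ to $v'=v+Ld\e$. Summing \eqref{E:step} shows that its shear is
\begin{equation}\label{E:run}
\frac{F(v')-F(v)}{d\e}+O(1/\e)+o(L)+O_\omega(1).
\end{equation}
The last term accounts for the difference between the transversal and a $Y$-curve at the two ends. If the run stays in a fixed compact subset of $Z$, the term $O(1/\e)$ can be omitted, since the middle term in \eqref{E:step} is then $o(1)$.

For a maximal run, $v$ and $w-v'$ are both comparable to $\e$. So by \eqref{E:H},
\begin{equation}\label{E:J}
F(v')-F(v)=J_Z+O(1),\qquad\text{where}\qquad J_Z=Q(Z)+\Delta(Z)\log(w/\e).
\end{equation}
Comparison with the integral $\int_0^wF=\mu(Z)$ shows that a maximal run lasts
\begin{equation}\label{E:time}
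(\mu(Z)+o(1))/(d\e).
\end{equation}

Consider now an orbit in the $\delta$-interior of $U'$. By the routes in Section \ref{S:moves}, between two maximal runs it follows $O(1)$ old edges. It passes the saddles at their ends at distance at least $\delta\e$. This transition contributes $O(1/\e)+O_\omega(1)$ to the shear, and $O_\omega(\log(1/\e))$ to the time.

In each period the orbit crosses $U$ exactly once, hence always with the same orientation. It crosses $V$ only in the move $\I\to\II$, and then $d_U/d_V=\theta$. Set $J=J_U+\theta J_V$. By \eqref{E:UV},
\begin{equation}\label{E:cases}
J=(1-\theta)Q(U)\ \text{ if $\omega$ is balanced,}\qquad |J|\to\infty\ \text{ if it is not.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:shear}]
Let $w$, $F$ and $d$ refer to $U$. Consider a point $x$ in the $\delta$-interior of $U'$ such that both $x$ and its time $t$ image under $\omega_\e$ lie in the $\delta$-interior of $U$. By Lemma \ref{L:tame} and the invariance of $\mu$, the other points have measure at most $2\mu(V)+\mu(V')+C\sqrt\delta$.

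Let $wu$ and $wu'$ be the first and last intersections of this orbit segment with the transversal of $U$. For small $\e$ we have $u,u'\in[\delta/2,1-\delta/2]$. The initial and final incomplete circuits contribute $O_\omega(1)$ to both shear and time. Let $n$ be the number of runs that reach the right end of $U$, and put
$$s=u'-u+n.$$
This is the distance drifted in $U$, in units of $w$. If $n\geq1$, then $\delta n\leq s\leq2n$. In all cases $|u'-u|\leq s/\delta$.

Add up \eqref{E:run} over the runs, and include the transitions. There are $O(s/\e)$ circuits in the runs. Using \eqref{E:J},
$$d\e\,\sigma_t(x)=F(wu')-F(wu)+nJ+O(n)+o(s)+O_\omega(\e).$$
By Lemma \ref{L:tame}, $F(wu')-F(wu)=Q(U)(u'-u)+O(s)$.

We also have $t=O(s/\e)+O_\omega(1)$. For $n\geq1$ this follows from \eqref{E:time}. For $n=0$ it follows because $wF=O(1)$ on the $\delta/2$-interior. Thus for $t\geq T(\omega)$ we have $\e t=O(s)$, and the error $O_\omega(\e)$ is at most $s$. For such $t$ and small $\e$,
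$$d\e\,\sigma_t(x)=Q(U)(u'-u)+nJ+O(s).$$

If $n=0$, the main term is $Q(U)s$. If $\omega$ is balanced, it is $Q(U)(s-\theta n)$ by \eqref{E:cases}, and $\theta n\leq s/2$. If $\omega$ is unbalanced and $n\geq1$, then $nJ$ dominates for small $\e$. In each case the main term has absolute value at least $|Q(U)|s/2$. Since $\e t=O(s)$, we obtain $|\sigma_t(x)|>Kt$ once $Q_*$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:charge}]
By \eqref{E:time}, a strip of width $\e$ that crosses $Z$ covers area $\mu(Z)/d_Z+o(1)$ in doing so. This and the routes give (1).

Apply \eqref{E:run} and \eqref{E:J} to one period of the middle orbit of $U'$. Its shear is $(J+O(1))/(d_U\e)$; tameness of $U$ is not used here. By Lemma \ref{L:tame} applied to $U'$, this shear times the width $w'$ of $U'$ is $Q(U')+O(1)$. So
$$Q(U')=\frac{w'}{d_U\e}\,J+O(1).$$
The factor in front of $J$ is $m/(m+1)$ for $\II\to\I$ and 1 otherwise. Now (2) and the first part of (3) follow from \eqref{E:cases}.

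For a twist of a balanced diagram, $Q=\ell^+-\ell^-$ before and after the move, by \eqref{E:ell}. The edge that is replaced cancels from this difference. The other edges persist, and their values of $\ell$ vary continuously.
\end{proof}

\section{Special flows over Liouville rotations}\label{S:spec}

\begin{prop}\label{P:spec}
Let $\alpha$ be irrational, and suppose $q_n^4|\alpha-p_n/q_n|\to0$ for a sequence of reduced fractions. Let
$$f(x)=-c\log(2\sin\pi x)+h(x),\qquad0<x<1,$$
where $c>0$, $h\in C^1[0,1]$, and $\inf f>0$. The special flow $T_t$ over $Rx=x+\alpha$ with roof $f$ has simple and purely singular spectrum.
\end{prop}

We do not assume $h(0)=h(1)$. Singularity is essentially known \cite{FL,CFKU}, but it will come out of the proof of simplicity.

Write $g\circ T_t=e^{2\pi itA}g$, and let $\nu_g$ be the spectral measure of $g$. We use the following standard fact \cite{KS}. If a unitary flow does not have simple spectrum, there are non-zero $g_1,g_2$ with orthogonal cyclic subspaces and equal spectral measures. For any such pair and any cyclic subspace $\cZ$,
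\begin{equation}\label{E:KS}
\dist(g_1,\cZ)^2+\dist(g_2,\cZ)^2\geq\|g_1\|^2.
\end{equation}
This is Bessel's inequality in each fiber of the spectral decomposition.

Put $G(u)=-c\log(2\sin\pi u)+(h(1)-h(0))u+\text{const}$, with the constant chosen so that $\min G=0$. This function is convex and tends to infinity at both ends of $(0,1)$. It is comparable to $(u-u_0)^2$ near its minimum point $u_0$.

Write $p/q$ for $p_n/q_n$, write $\{\cdot\}$ for the fractional part, and let $S_kf=\sum_{j<k}f\circ R^j$. We have
$$\prod_{j<q}\big|2\sin\pi(x+j/q)\big|=|2\sin\pi qx|,\qquad\sum_{j<q}\{x+j/q\}=\{qx\}+\frac{q-1}2.$$
For an absolutely continuous periodic function, the sum over $x+j/q$ differs from $q$ times the integral by $o(1)$. Since $\alpha$ is very close to $p/q$, there are therefore $t_n\to\infty$ with
\begin{equation}\label{E:Sq}
S_qf(x)=t_n+G(\{qx\})+o(1),
\end{equation}
uniformly for $\{qx\}$ in a compact subset of $(0,1)$.

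For a finite union of intervals $I\subset(0,1)$, let $D_n(I)$ be the set of points $(x,s)$ under the roof with $\{q_nx\}\in I$.

\begin{lem}\label{L:weak}
If $\beta$ is real, continuous, even and 1-periodic, and $g\in L^2$, then
$$\big\|\beta(t_nA)(1_{D_n(I)}g)\big\|^2\to\int_I\int_\bR\beta(\xi G(u))^2\,d\nu_g(\xi)\,du.$$
\end{lem}

\begin{proof}
Approximate $\beta^2$ by trigonometric polynomials. It then suffices to show, for each integer $k\geq0$, that
$$\big\langle(1_{D_n(I)}g)\circ T_{kt_n},\,1_{D_n(I)}g\big\rangle\to\int_I\langle g\circ T_{-kG(u)},g\rangle\,du.$$
We may assume that $g$ is continuous, with compact support in the open region under the roof. Let $z=(x,s)$ and $u=\{qx\}$. By \eqref{E:Sq},
$$T_{kt_n}z=T_{-kG(u)+o(1)}(R^{kq}x,s),\qquad R^{kq}x=x+o(1/q),$$
outside a set of arbitrarily small measure. So in measure, $T_{kt_n}z$ is close to $T_{-kG(u)}z$ and has almost the same value of $u$ as $z$. The pairs $(z,u)$ become equidistributed for the product of area and Lebesgue measure. This gives the limit.
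\end{proof}

\begin{lem}\label{L:tower}
Let $g_1,g_2\in L^2$ and $\eta>0$. For every sufficiently short interval $I$ containing $u_0$, there are cyclic subspaces $\cZ_n$ with
$$\limsup_n\dist(1_{D_n(I)}g_i,\cZ_n)^2\leq\eta|I|,\qquad i=1,2.$$
\end{lem}

\begin{proof}
Since $\|1_{D_n(I)}g\|^2\to|I|\,\|g\|^2$ for every $g$, we may again assume that the $g_i$ are continuous, with compact support in the open region under the roof.

We first bound the shear. Fix $u$ near $u_0$. Apply the identity $(1-y)^{-1}=(1-y^q)^{-1}\sum_{j<q}y^j$ with $y=e^{2\pi i(l+u)/q}$. It shows that the function $l\mapsto\cot\pi((l+u)/q)$ on $\bZ/q\bZ$ has normalized Fourier coefficients bounded independently of $q$. By Parseval's identity, its sums along $l,l+p,\ldots,l+(k-1)p$ have mean square $O(qk)$, for $k\leq q$. Replacing $p/q$ by $\alpha$, and adding the sums of $h'$, changes these sums by $O(q)$. Hence
$$\frac1q\sum_{l<q}\big|S_kf'((l+u)/q)\big|=O(q)\qquad\text{for }k\leq q.$$
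Integrate over $u\in I$ and average over $k$. We find an interval $I_n=(l+I)/q$ for which the numbers $e_k=\int_{I_n}|S_kf'|$, $0\leq k<q$, have average $O(|I|)$.

Consider the tower $\{T_\tau(x,0):x\in I_n,\ 0\leq\tau<t_n-1\}$. By \eqref{E:Sq} it is embedded, and it differs from $D_n(I)$ by a set of measure $o(1)$. Discard the parts lying over those $R^kI_n$ for which $e_k>|I|^{1/2}$. There are $O(q|I|^{1/2})$ such intervals. They are spaced at scale $1/q$, at distance at least a constant times $1/q$ from the singularity. So the discarded area is $O(|I|^{3/2}\log(1/|I|))$.

Fix $x_0\in I_n$. On a remaining level, $S_kf$ varies by at most $|I|^{1/2}$ on $I_n$, and $f\circ R^k$ varies by $O(|I|)$. So on the rest of the tower, $g_i(T_\tau(x,0))$ is uniformly close to $g_i(T_\tau(x_0,0))$, provided $I$ is short and $n$ is large. The latter functions depend only on $\tau$. They can be approximated by step functions of $\tau$ with one small common step. Such step functions lie in the cyclic subspace generated by the indicator of the bottom step.
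\end{proof}

\begin{proof}[Proof of Proposition \ref{P:spec}]
Let $g$ be a unit vector whose spectral measure is supported in $\{1/K\leq|\xi|\leq K\}$. For small $\e$, let $\beta$ be as in Lemma \ref{L:weak}, with $0\leq\beta\leq1$, equal to 1 within $\e/2$ of $\bZ$, and supported within $\e$ of $\bZ$. Put $B_n=\beta(t_nA)$. By Lemma \ref{L:weak},
\begin{equation}\label{E:low}
\lim_n\|B_ng\|^2\geq|\{G\leq\e/(2K)\}|\geq c'\sqrt\e,
\end{equation}
where $c'>0$ depends only on $K$ and $G$.

If $\nu_g$ were absolutely continuous, the Riemann--Lebesgue lemma would give $\|B_ng\|^2\to\int_0^1\beta^2\leq2\e$. This contradicts \eqref{E:low} for small $\e$. So the spectrum is singular.

Next let $I=\{G\leq K\e\}$, an interval of length $O(\sqrt\e)$. If $u\notin I$, $1/K\leq|\xi|\leq K$ and $\beta(\xi G(u))\neq0$, then $|\xi|G(u)$ is within $\e$ of a positive integer $k$. On each side of $u_0$, convexity shows that the preimage of $[k-\e,k+\e]$ under $|\xi|G$ has at most $2\e$ times the length of the preimage of $[k-1+\e,k+\e]$. Summing over $k$, these $u$ have measure at most $2\e$. By Lemma \ref{L:weak},
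\begin{equation}\label{E:up}
\lim_n\|B_n(g-1_{D_n(I)}g)\|^2\leq2\e.
\end{equation}

Suppose the spectrum is not simple. The flow is ergodic, so the eigenvalue 0 is simple. Hence for some $K$ there are unit vectors $g_1,g_2$ as in \eqref{E:KS} whose spectral measure is supported in $\{1/K\leq|\xi|\leq K\}$. The vectors $B_ng_1,B_ng_2$ also have orthogonal cyclic subspaces and equal spectral measures. Let $\cZ_n$ be given by Lemma \ref{L:tower}. The contraction $B_n$ maps $\cZ_n$ into itself, so \eqref{E:up} gives
$$\limsup_n\dist(B_ng_i,\cZ_n)^2\leq4\e+2\eta|I|.$$
For small $\eta$, and then small $\e$, this contradicts \eqref{E:KS} and \eqref{E:low}.
\end{proof}

\section{The mixing flow}\label{S:limit}

We now prove Theorem \ref{T:eigen}. Apply Lemma \ref{L:family} to the starting diagram of Section \ref{S:moves}. Beginning at the center of $\cB$, perform rounds numbered $j=4,5,\ldots$. In round $j$ use $m=2^j$ for $\II\to\I$ and $m=j$ for $\I\to\II$.

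In each round we insert a \emph{pause}, which is a finite sequence of further twists. We pause at a balanced diagram if the round has one, and otherwise at the starting diagram.

Let $\omega_1,\omega_2,\ldots$ be the successive flows. After constructing $\omega_k$ we choose a small closed ball about it, inside the previous ball, and keep all later flows in its interior. We take its radius to be at most $1/k$ times the smallest cylinder width of $\omega_k$. The flows then converge to a real-analytic flow $\omega_\infty\in\cB$ with the required eigenvalues. Each condition below is met by taking the next $\e$, or the next ball, small enough.

\bold{Areas.}
Let $v_j=\mu(V)$ at the start of round $j$. In the non-orientable case $v_j=0$. Otherwise, by Proposition \ref{P:charge}(1), we can arrange
$$v_{j+1}\leq\frac j{j+1}(v_j+2^{-j})+2^{-j},$$
with $\mu(V)\leq v_j+2^{1-j}$ throughout the round. So $jv_j$ is bounded, and $\mu(V)=O(1/j)$ in round $j$.

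\bold{Charges.}
In round $j\geq5$ we can keep $U$ $2^j$-tame. Let $Q_j$ be the largest of the thresholds in Proposition \ref{P:shear} for the moves of that round, with $K=j$, $\kappa=2^j$ and $\delta=2/(j+1)$. These numbers are known before the construction begins.

We can ensure $|Q(U)|\geq Q_j$ throughout round $j$, for every $j\geq5$. Indeed, every round has a move from an unbalanced diagram, and by Proposition \ref{P:charge} such a move makes $|Q(U)|$ as large as we please. Before the next such move there are only boundedly many main moves, whose parameters are known. Each of them at worst halves $|Q(U)|$ and subtracts a known constant. There may also be any number of twists of balanced diagrams, but we can make their total effect less than 1.

\bold{Shear.}
By Proposition \ref{P:shear}, there is a constant $C_1$ with the following property. For each move in round $j\geq5$ there is a time $T$ such that, for all small $\e$, the new flow satisfies
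\begin{equation}\label{E:Sj}
\mu\{|\sigma_t|\leq jt\}<C_1/\sqrt j
\end{equation}
for all $t\geq T$. Let $T_j$ be this time for the first move of round $j$. We arrange by induction that every later flow satisfies \eqref{E:Sj} for all $t\geq T_j$.

Suppose the current flow does, and make a move in round $i\geq j$. Beyond some time $T$ independent of $\e$, the new flow satisfies \eqref{E:Sj} with $i$ in place of $j$, which is stronger. On the compact interval $[T_j,T]$, inequality \eqref{E:Sj} is an open condition on the flow. This is because $|\sigma_t(x)|$ is continuous in $(\omega,t,x)$ for $x\notin\Sigma$. So it survives for small $\e$. Only finitely many $j$ are involved at each step.

By Fatou's lemma, $\omega_\infty$ satisfies $\mu\{|\sigma_t|<jt\}\leq C_1/\sqrt j$ for $t\geq T_j$. Hence $|\sigma_t|/t\to\infty$ in measure.

\bold{Pauses.}
Fix continuous functions $f_1,f_2,\ldots$ on $M$, bounded by 1, with dense linear span in $L^2$. Given $j$ and $\eta>0$, consider the following conditions on a flow in $\cB$.
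\begin{enumerate}
\item[(a)] For some $T$ we have $\|A_Tf_i-\int f_i\|_2<\eta$ for all $i\leq j$.
\item[(b)] Some cyclic subspace is at distance less than $\eta$ from each of $f_1,\ldots,f_j$.
\item[(c)] Some continuous $\beta:\bR\to[0,1]$ satisfies $\int\beta(\xi)(1+\xi^2)^{-1}d\xi<\eta$, and $\int(1-\beta)\,d\nu_{f_i}<\eta$ for all $i\leq j$.
\end{enumerate}
All three are open conditions, since the operators $f\mapsto f\circ\varphi_t$ depend strongly continuously on $(\omega,t)$.

At the pause in round $j$, choose an edge that occurs on both sides of $U$. As a trial, twist along it and its successors infinitely often, respecting all the requirements above. The trial sequence converges to a flow $\omega_*$, as close as we like to the flow at the start of the pause. All other edges persist in $\omega_*$, and so does the small cylinder, which we call $V_*$. Let $U_*$ be the complement of its closure.

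An arc across $U$ joining the two copies of a point of the chosen edge is a closed transversal for $\omega_*$ on $U_*$. The return map is a rotation. Its rotation number $\alpha$ is a ratio of two periods. This ratio is rational for each flow in the trial sequence, and it changes at each twist. If the trial values of $\e$ decrease fast enough, $\alpha$ is irrational and satisfies the hypothesis of Proposition \ref{P:spec}. In particular $\omega_*$ is ergodic on $U_*$.

The return time has one singular point, whose orbit ends at the terminal saddle of the chosen edge. An orbit just to its right passes all left sectors of $U$ at one common distance, since the edges between them persist. An orbit just to its left passes all right sectors in the same way. After rescaling the circle to length 1, Lemma \ref{L:family} shows that the return time is
$$c^-\log\frac1x+c^+\log\frac1{1-x}+\text{(a $C^2$ function on $[0,1]$)}.$$
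If the diagram is balanced, Proposition \ref{P:spec} applies. The spectrum on $U_*$ is then simple and singular.

Let $\eta_j=5\mu(V_*)^{1/2}+1/j$, and note that $\eta_j\to0$. Splitting each $f_i$ into its parts on $U_*$ and $V_*$, we see that $\omega_*$ satisfies (a) with $\eta=\eta_j$. In the balanced case it also satisfies (b) and (c). By openness, so does some flow in the trial sequence. We end the pause at that flow, and choose its ball so that the same conditions hold on the whole ball.

Thus $\omega_\infty$ satisfies (a) for all $j$, so it is ergodic. By Proposition \ref{P:mix}, it is mixing.

Under the last hypothesis of Theorem \ref{T:eigen}, it also satisfies (b) and (c) for all $j$. Condition (b) shows that any two vectors are arbitrarily close to a common cyclic subspace. By \eqref{E:KS}, the spectrum is simple. Condition (c) shows that each $\nu_{f_i}$ is singular, so the spectrum is purely singular.

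\bold{No saddle connections.}
Suppose $\omega_\infty$ has a saddle connection $\gamma$. For large $k$, the corresponding separatrix of $\omega_k$ follows $\gamma$ and arrives at transverse distance $|\int_\gamma\omega_k|$ from the terminal saddle. By our choice of radii, this is less than every cylinder width of $\omega_k$ once $k$ is large.

But an edge that misses a saddle is separated from it by a whole cylinder. So the distance is zero, and $\gamma$ is homotopic, relative to its endpoints, to an edge of $\omega_k$ for all large $k$. This edge never receives non-zero flux, contrary to the definition of a round. Theorem \ref{T:eigen} is proved. \qed

\section{Surfaces of Euler characteristic at least $-1$}\label{S:small}

The following proposition completes the proof of Theorem \ref{T:main}. It rests on classical facts about surface flows, for which see \cite{NZ}; compare also \cite{Gu}.

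\begin{prop}
If $\chi(M)\geq-1$, no smooth area preserving flow on $M$ with only non-degenerate fixed points and no saddle connections is mixing.
\end{prop}

\begin{proof}
Suppose there is such a mixing flow. A center or a closed orbit would lie in an open set of closed orbits, contradicting ergodicity. So all fixed points are saddles, there are $-\chi(M)$ of them, and $\chi(M)\in\{0,-1\}$.

There are recurrent orbits that are not closed, so there is a closed transversal $\Gamma$. By Maier's theorem, applied on the orientation cover if necessary, every non-constant orbit meets $\Gamma$. The return map $T$ is ergodic. It is a local isometry for transverse length, except at points whose orbits reach a saddle before returning.

If $\chi(M)=0$, then $T$ is an isometry of a circle, hence an irrational rotation, and the return time is smooth. A special flow over a rotation with a roof of bounded variation is not mixing \cite{Ka80}.

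If $\chi(M)=-1$, there are two incoming separatrices, so $T$ exchanges two arcs. It reverses at least one of them, say $I$, since otherwise an orientation of $\Gamma$ would extend to orient $M$. If it reverses both, it is a reflection of $\Gamma$, which is not ergodic.

Otherwise there is a rotation $R$ with $T=R$ off $I$ and $T=RS$ on $I$, where $S$ is the reflection of $\Gamma$ that preserves $I$. For almost every $x\in I$, let $n$ be the first return time of $Sx$ to $I$ under $R$. Then $y=T^nx=R^nSx$. Since $SRS=R^{-1}$, the point $R^jSy=SR^{n-j}Sx$ is outside $I$ for $0<j<n$, and equals $x$ for $j=n$. Hence $T^{2n}x=x$. This contradicts the absence of closed orbits.
\end{proof}

\end{document}
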